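\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Rational spectral radii on surface groups]{Rational spectral radii for random walks on surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sarnak asked whether the spectral radius of the standard random walk on a surface group is transcendental. We prove that transcendence is not forced by the group: every closed orientable surface group of genus at least $47$ carries a symmetric, admissible, finitely supported probability measure with rational weights and rational spectral radius. Consequently, some one-ended hyperbolic group has a Cayley graph with rational spectral radius. In genus at least $7$, the same construction gives random walks whose Green function takes rational values, whose Martin kernels are devil's staircases, and whose Green distance satisfies no counting estimate with a power saving.
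\end{abstract}

\maketitle

\section{Introduction}
\subsection{The spectral radius of a random walk}
Let $\Gamma$ be a finitely generated group with neutral element $e$ and let $\mu$ be a probability measure on $\Gamma$. All our measures are finitely supported, symmetric and \emph{admissible}, the last word meaning that the support generates $\Gamma$. The Markov operator $P_\mu\varphi(x)=\sum_s\mu(s)\varphi(xs)$ is self-adjoint on $\ell^2(\Gamma)$. The top of its spectrum is the \emph{spectral radius}
$$\rho(\mu)=\limsup_{k\to\infty}\mu^{*k}(e)^{1/k}.$$
When $\mu$ is uniform on a generating set, this is the spectral radius of the Cayley graph. Kesten \cite{Kesten} proved that $\rho(\mu)<1$ exactly when $\Gamma$ is non-amenable. In that case the \emph{Green function}
$$G(x,x')=\sum_{k\geq0}\mu^{*k}(x^{-1}x')$$
is the kernel of the bounded operator $(I-P_\mu)^{-1}$.

On a virtually free group, these quantities can be computed. Finite sets disconnect the group, and this leads to a finite system of polynomial equations. The series $\sum_k\mu^{*k}(e)r^k$ is therefore algebraic, and $\rho(\mu)$ is an algebraic number whenever the weights of $\mu$ are rational, see \cite{Woess} and \cite{Lalley}.

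\subsection{Exact values on surface groups}
This mechanism disappears in a one-ended hyperbolic group. The test case is the surface group
$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid a_1b_1a_1^{-1}b_1^{-1}\cdots a_gb_ga_g^{-1}b_g^{-1}\rangle,\qquad g\geq2.$$
For its standard generators, increasingly accurate estimates of the spectral radius were obtained in \cite{BCCH}, \cite{Nagnibeda} and \cite{Gouezel}. Sarnak asked whether this number is transcendental, see \cite{GH} and \cite[Section~6]{BodartOsin}. In the same direction, Gou\"ezel and Lalley \cite{GL} expect the series $\sum_k\mu^{*k}(e)r^k$ to be non-algebraic on cocompact Fuchsian groups. Transcendental spectral radii are known to occur in other classes of groups \cite{KassabovPak}, \cite{BodartOsin}.

The general form of Sarnak's question is whether the spectral radius of a Cayley graph of a one-ended hyperbolic group is always transcendental. To our knowledge, no random walk with rational, or even algebraic, weights on such a group was known to have an algebraic spectral radius. We answer the general question in the negative.

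\begin{theorem}\label{thmradius}
For every $g\geq47$, there is a symmetric, admissible, finitely supported probability measure $\mu$ on $\Gamma_g$ whose weights and spectral radius are rational.
\end{theorem}

\begin{corollary}\label{corCayley}
For every $g\geq 47$, there is $N\geq1$ such that the one-ended hyperbolic group $\Gamma_g\times\Z/N\Z$ has a Cayley graph with rational spectral radius.
\end{corollary}

\begin{remark}
Our measures charge more than the standard generators, and Sarnak's question for those generators is left open. Each of our walks is solved at a single value of the spectral parameter $r$, so the expectation of Gou\"ezel and Lalley is not contradicted either.
\end{remark}

\subsection{Green function and Martin kernel}
By Ancona's theorem \cite{Ancona}, the \emph{Martin kernel}
$$K(x,\xi)=\lim_{w\to\xi}\frac{G(x,w)}{G(e,w)}$$
exists and is continuous in $\xi$ on the Gromov boundary of a hyperbolic group. The \emph{Green distance} of Blach\`ere and Brofferio \cite{BB} is $d_G(x,x')=-\log (G(x,x')/G(e,e))$.

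On a surface group, several natural formulas for these objects have been ruled out. Gou\"ezel, Math\'eus and Maucourant \cite{GMM} showed that $d_G$ is never within bounded distance of a multiple of a word distance. The point is that a continuous function on a connected boundary cannot vary within a discrete set. Dussaule and Gekhtman \cite{DG} proved the same for several classes of relatively hyperbolic groups. The solution of the singularity conjecture by B\'enard \cite{Benard} and by Kosenko and Tiozzo \cite{KT} excludes the hyperbolic distance as well. Our second result shows that $G$ can nevertheless have a finite description, and that the Martin kernel can be locally constant outside a nowhere dense set.

\begin{theorem}\label{thmGreen}
For every $g\geq7$, there is a symmetric, admissible, finitely supported probability measure $\mu$ on $\Gamma_g$, with rational weights, such that the following holds.
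\begin{enumerate}
\item Every value of $G$ is rational. More precisely, $G(e,x)$ is obtained by multiplying rational matrices, taken from a finite list, along the path from $e$ to $x$ in a spanning tree with finitely many cone types.
\item For every $x\neq e$, the continuous function $K(x,\cdot)$ is non-constant, and it is locally constant on an open dense subset of the circle $\partial\Gamma_g$.
\end{enumerate}
\end{theorem}

\subsection{Counting for the Green distance}
Let $\mathcal N(T)$ be the number of $x\in\Gamma_g$ with $d_G(e,x)\leq T$. Cantrell \cite{Cantrell} proved that $\mathcal N(T)$ is asymptotic to a constant times $\mathrm e^{T}$. For a distance coming from a negatively curved Riemannian metric on the surface, the corresponding asymptotic has an exponentially small relative error \cite{PS}. This fails for Green distances.

\begin{theorem}\label{thmcount}
For the measure of Theorem~\ref{thmGreen}, there are no constants $c>0$ and $s'<s$ such that $\mathcal N(T)=c\,\mathrm e^{sT}+O(\mathrm e^{s'T})$.
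\end{theorem}

\subsection{Organization of the paper}
We prescribe the Green function first and read off the measure afterwards. Section~\ref{secbackground} describes $\Gamma_g$ as a tree of free sheets, joined along lines, and collects the linear algebra we need.

\medskip
Seen from a line, the half-plane behind it acts as a convolution operator of infinite range. We arrange that this operator is encoded by one auxiliary variable at each point of the line. Section~\ref{seclocal} builds three mutually compatible covariances for these variables: around a vertex, along a line and on a polygon. Compatibility reduces to one equation in four parameters, and an elliptic curve provides enough rational solutions.

\medskip
In Section~\ref{secglobal}, we glue these pieces by the formula for the inverse covariance of a decomposable Gaussian model, see \cite[Chapter~5]{Lauritzen}. We obtain a random walk and a fundamental solution given by products of matrices.

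\medskip
Most of the covariance on a polygon is still free at this stage. In Section~\ref{secradius}, we use it to reach the spectral radius by solving a linear equation with rational coefficients. In Section~\ref{secGreen}, we use it to produce a transfer matrix of rank one, from which Theorems~\ref{thmGreen} and~\ref{thmcount} follow.

\section{Background on surface groups and Gaussian vectors}\label{secbackground}
\subsection{Sheets, polygons and lines}
Fix $g\geq7$ and write $\Gamma=\Gamma_g$ and $p=2g$. Set $c_{2i-1}=a_i$ and $c_{2i}=b_ia_i^{-1}b_i^{-1}$, with indices modulo $p$. Then $\Gamma$ is the multiple HNN extension of the free group $F=\langle c_1,\dots,c_p\mid c_1\cdots c_p\rangle$ with stable letters $b_i$ and relations $c_{2i}=b_ic_{2i-1}^{-1}b_i^{-1}$.

We call the elements of $\Gamma$ \emph{vertices}, the cosets $xF$ \emph{sheets} and the cosets $x\langle c_j\rangle$ \emph{lines}. The map $w\mapsto wb_i$ sends the line $x\langle c_{2i}\rangle$ onto the line $xb_i\langle c_{2i-1}\rangle$ and preserves adjacency. We say that these lines, and their corresponding vertices, \emph{face} each other. The sheets and the pairs of facing lines are the vertices and edges of the Bass--Serre tree. Each vertex of $\Gamma$ lies on $p$ lines and faces one vertex across each of them.

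A \emph{polygon} is a cyclically ordered set $\{xc_1\cdots c_j:0\leq j<p\}$. Each of its sides lies in a line. A \emph{corner} is a polygon together with one of its vertices. There are $p$ corners at a vertex $w$, one for each pair of consecutive lines $w\langle c_j\rangle$, $w\langle c_{j+1}\rangle$. The elements $c_1\cdots c_j$, $0<j<p$, form a free basis of $F$. Hence the vertices and polygons of a sheet, joined by the corners, form a tree, which we call the \emph{incidence tree}.

\subsection{Gaussian vectors}
Gaussian vectors are centered. They only serve as a language for positive definite matrices. The \emph{precision} is the inverse of the covariance, viewed as an operator or as a quadratic form. We use three elementary facts.
\begin{enumerate}[(G1)]
\item The precision of a sub-vector is obtained by minimizing the precision over the other coordinates, that is, by taking a Schur complement.
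\item The row of the precision indexed by a coordinate is the unique linear form $\alpha$ such that, for every linear form $\psi$, $\Cov(\alpha,\psi)$ is the coefficient of this coordinate in $\psi$.
\item Let $C$ be a covariance matrix and let $C_{II}$ be a principal submatrix. Then $C^{-1}-C_{II}^{-1}$, where the second term is padded with zeros, is positive semi-definite. It annihilates $C_{\cdot I}C_{II}^{-1}\xi$ for every $\xi\in\R^I$.
\end{enumerate}
The last vector agrees with $\xi$ on $I$. We call it the \emph{extension} of $\xi$.

\section{The local model}\label{seclocal}
\subsection{Rational parameters}
Let $0<\epsilon<\lambda<1/2$ and $0<q,\theta<1$. We write
$$n=\epsilon\Big(\frac1{\lambda^2-\epsilon^2}-1\Big),\quad Z=q^{-g}+q^g,\quad Z'=q^{-g}-q^g,\quad \delta=\frac1\lambda-\lambda,\quad t=\frac{1-\lambda}{\lambda\delta^2}.$$
We say that $(\lambda,\epsilon,q,\theta)$ is \emph{balanced} if
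\begin{equation}\label{balanced}
(n/\epsilon)^2(\lambda+\epsilon\theta)(\lambda+\epsilon/\theta)=\epsilon^2Z^2.
\end{equation}

\begin{lemma}\label{lemrational}
For every $\lambda_*\in(0,1/2)$, there is a sequence of rational balanced quadruples along which $\lambda\to\lambda_*$, $\epsilon\to0$ and $q/(t\epsilon^2)\to1$.
\end{lemma}

\begin{proof}
If $\lambda=\lambda_*$, $q=t\epsilon^2$ and $\epsilon$ is small, then (\ref{balanced}) has a solution $\theta\in(0,1)$. So it is enough to approximate a given real balanced quadruple by rational ones.

Define $\varrho>1$ by $\varrho^2=(\lambda+\epsilon/\theta)/(\lambda+\epsilon\theta)$ and put $c=Z(\varrho-1/\varrho)$. The definition of $\varrho$ and (\ref{balanced}) read
$$\frac\lambda\epsilon=\frac{1-\theta^2\varrho^2}{\theta(\varrho^2-1)},\qquad \lambda^2-\epsilon^2=\frac{1-\theta^2}{1+c\theta-\theta^2}.$$
Since $(1-\theta^2\varrho^2)^2-\theta^2(\varrho^2-1)^2=(1-\theta^2)(1-\theta^2\varrho^4)$, they amount to $\theta<\varrho^{-2}$ and
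\begin{equation}\label{param}
\lambda=\frac{1-\theta^2\varrho^2}{\sqrt{\Psi(\theta)}},\quad \epsilon=\frac{\theta(\varrho^2-1)}{\sqrt{\Psi(\theta)}},\quad\text{where }\Psi(X)=(1-\varrho^4X^2)(1+cX-X^2).
\end{equation}
It thus suffices to approximate $(\varrho,q,\theta)$ by rational triples for which $\Psi(\theta)$ is a rational square.

We have $Z=\varrho(\lambda/\epsilon+\theta)n/\epsilon>3\varrho$, hence $c>\varrho^2-\varrho^{-2}$. Under this open condition, the negative root $X_-$ of $1+cX-X^2$ lies in $(-\varrho^{-2},0)$, and $\Psi$ has four distinct roots. The curve $Y^2=\Psi(X)$, with origin $(\varrho^{-2},0)$, is then an elliptic curve. Its real identity component is the oval over $[X_-,\varrho^{-2}]$. When this oval is identified with $\R/\Z$, the point $(0,1)$ corresponds, up to sign, to
$$\frac12\int_0^{\varrho^{-2}}\frac{dX}{\sqrt{\Psi}}\Big/\int_{X_-}^{\varrho^{-2}}\frac{dX}{\sqrt{\Psi}}.$$
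For fixed $\varrho$, this number is an analytic function of $c$ and is smaller than $1/2$. It tends to $1/2$ as $c\to\infty$, because the integrals over $[X_-,0]$ and $[0,\varrho^{-2}]$ have orders $c^{-1}$ and $c^{-1/2}$. So it is not constant.

We can therefore move $\varrho$, and then $q$, to nearby rational values for which $(0,1)$ does not have order at most $12$. By Mazur's theorem \cite{Mazur}, a rational torsion point of an elliptic curve over $\mathbb Q$ has order at most $12$. Hence the multiples of $(0,1)$ are dense in the oval, and their abscissas approximate $\theta$.
\end{proof}

From now on we work with such a sequence, and we discard finitely many of its terms whenever needed. \emph{The limit} always refers to this sequence. In limiting values, $\lambda$ stands for $\lambda_*$. Equation (\ref{balanced}) gives $\theta=O(\epsilon^{2p-1})$.

\subsection{The process along a line}
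Put $\lambda_\pm=\lambda\pm\epsilon$ and $\delta_\pm=1/\lambda_\pm-\lambda_\pm$. Let $(X_k^+)$ and $(X_k^-)$, $k\in\Z$, be independent stationary Gaussian sequences with covariances $\lambda_\pm^{|k|}/\delta_\pm$. Let $u_k$ be further independent variables of variance $\theta/n$, and set
$$y_k=\frac{X_k^++X_k^-}{\sqrt2},\qquad z_k=\frac{X_k^+-X_k^-}{\sqrt2},\qquad v_k=z_k+\theta y_k+u_k.$$
Denote by $U$ the adjacency operator of $\Z$. The precision of $X^\pm$ is $\lambda_\pm+1/\lambda_\pm-U$. So the precision of $(v,y,z)$ is
\begin{equation}\label{energy}
\mathcal E=\langle(\Lambda-U)y,y\rangle-2n\langle v,y\rangle+\langle(\Lambda'-U)z,z\rangle-\frac{2n}\theta\langle v,z\rangle+\frac n\theta\langle v,v\rangle,
\end{equation}
where $\Lambda-n\theta=\Lambda'-n/\theta=\lambda+\lambda/(\lambda^2-\epsilon^2)>2$. Note that $\mathcal E$ has no term in $yz$.

Write $\mathbb E(y_0|v_0)=\beta v_0$ and $Y=\Var(y_0|v_0)$. Let $(R_j)_{j\in\Z/p\Z}$ be independent of $v_0$, with
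$$\Cov(R_i,R_{i+j})=Y\chi_j,\qquad \chi_j=(q^{g-j}+q^{j-g})/Z,\qquad 0\leq j\leq p.$$
Its precision is a positive multiple of $q+1/q$ minus the adjacency operator of the cycle. We call \emph{wheel} the vector made of $v_0$ and the $p$ variables $y^{(j)}=\beta v_0+R_j$, and we denote its covariance by $W$. It has dihedral symmetry. Given $v_0$ and $y^{(\pm1)}$, the variable $y^{(0)}$ is independent of the others. We denote by $C_0$ the covariance of $(v_0,y^{(0)},y^{(1)})$.

We now enlarge the process so that each site carries a wheel. Set
$$\tau=\frac{Z}{\epsilon YZ'(1/q-q)},\qquad \kappa=\tau^2Y(1-\chi_2),\qquad P=\begin{pmatrix}1-\kappa\lambda&\kappa\\ \kappa&1-\kappa\lambda\end{pmatrix}.$$
In the limit, $Y\to1/\delta$, $\tau\sim t\delta\epsilon$ and $\kappa/\tau\sim t\epsilon$. In particular, $P$ is positive definite. Let $(u_k^+,u_{k+1}^-)$ be new independent pairs of covariance $\kappa P$, and define
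\begin{equation}\label{ports}
z_k^\pm=z_k+\kappa(z_{k\pm1}-\lambda z_k)+u_k^\pm,\qquad y_k^\pm=\beta v_k+\frac{z_k^\pm-\beta'v_k}\tau,
\end{equation}
where $\mathbb E(z_0^\pm|v_0)=\beta'v_0$.

\begin{lemma}\label{lemwheel}
The vector $(v_0,y_0,y_0^+,y_0^-)$ has the same law as $(v_0,y^{(0)},y^{(1)},y^{(-1)})$.
\end{lemma}

\begin{proof}
The conditional means given $v_0$ agree, so we condition on $v_0=0$. We have $\delta_-+\delta_+=2n\lambda/\epsilon$ and $\delta_--\delta_+=2(n+2\epsilon)$. Hence the conditional precision of $(y_0,z_0)$ is
$$\begin{pmatrix}(n/\epsilon)(\lambda+\epsilon\theta)&-2\epsilon\\-2\epsilon&(n/\epsilon)(\lambda+\epsilon/\theta)\end{pmatrix}.$$
By (\ref{balanced}), its determinant is $\epsilon^2Z'^2$. Call its last entry $1/\zeta$. Then $Y\zeta\epsilon^2Z'^2=1$, and $z_0$ is $2\epsilon\zeta y_0$ plus an independent variable of variance $\zeta$.

The two variables $z_{\pm1}-\lambda z_0-\epsilon y_0$ have variance $\lambda$. They are independent of each other and of $(v_0,y_0,z_0)$. Thus $z_0^\pm$ is the sum of three independent terms: $\epsilon(2\zeta+\kappa)y_0$, a variable of variance $\zeta$ shared by both signs, and a variable of variance $\kappa^2\lambda+\kappa(1-\kappa\lambda)=\kappa$ specific to each sign. Comparing with the covariance of $(R_0,\tau R_1,\tau R_{-1})$, we have to check that
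$$\kappa=\tau^2Y(1-\chi_2),\qquad \zeta=\tau^2Y(\chi_2-\chi_1^2),\qquad \epsilon(2\zeta+\kappa)=\tau\chi_1.$$
The first equality defines $\kappa$. The second follows from $\chi_2-\chi_1^2=(1/q-q)^2/Z^2$. The third follows from the first two and $1+\chi_2-2\chi_1^2=\chi_1(1/q-q)Z'/Z$.
\end{proof}

We complete $(v_k,y_k,y_k^+,y_k^-)$ to a wheel $\xi_k$. Its remaining coordinates are linear functions of $(v_k,y_k^+,y_k^-)$ plus a noise, taken independent for each $k$. The process $(\xi_k)$ is stationary and invariant under the reflection $k\mapsto-k$, $j\mapsto-j$. Let $H$ be its precision. Let $V$ be the covariance of the pair of \emph{adjacent corners} $(v_0,y_0,y_0^+)$ and $(v_1,y_1,y_1^-)$. The matrices $W$, $C_0$ and $V$ are rational.

\begin{proposition}\label{propline}
The following holds.
\begin{enumerate}[a)]
\item The row of $H$ indexed by $y_k$ is
\begin{equation}\label{lineeq}
\Lambda y_k-y_{k-1}-y_{k+1}-nv_k.
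\end{equation}
\item The operator $H$ is the sum of one copy of $W^{-1}$ for each site and one copy of $V^{-1}-C_0^{-1}\oplus C_0^{-1}$ for each pair of adjacent corners. The row of $V^{-1}$ indexed by $y_0$ has the form $Ly_0-L'y_0^+-Ev_0-y_1$.
\item Let $(v_k,y_k)$ be real numbers such that (\ref{lineeq}) vanishes for all $k$. Put
\begin{equation}\label{mirror}
\bar z=y,\qquad \bar y=v-\theta y,\qquad \bar v=\bar z+\theta\bar y.
\end{equation}
Build wheels $\bar\xi_k$ from $(\bar v,\bar y,\bar z)$ by the formulas above, with all noises equal to zero. Then every coordinate of $H\bar\xi$ vanishes, except possibly those indexed by the $y_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The joint precision $\widetilde{\mathcal E}$ of $(\xi,z)$ is $\mathcal E$ plus the precisions of the added noises. With $\mathbf z=(z_k,z_{k+1})$ and $\mathbf z'=(z_k^+,z_{k+1}^-)$, the pair $(u_k^+,u_{k+1}^-)=\mathbf z'-P\mathbf z$ contributes
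$$\kappa^{-1}\big(\langle P^{-1}\mathbf z',\mathbf z'\rangle-2\langle\mathbf z',\mathbf z\rangle+\langle P\mathbf z,\mathbf z\rangle\big).$$
This cancels the term $-2z_kz_{k+1}$ of $\mathcal E$. So distinct sites interact in $\widetilde{\mathcal E}$ only through $y_ky_{k+1}$ and $z_k^+z_{k+1}^-$, which involve adjacent corners only. We obtain $H$ by eliminating each $z_k$ within its own site. The added terms do not contain $y$, and there is no term in $yz$. This proves a).

Eliminating all the sites to the right of a site subtracts a form $S^+$ on its right corner. Eliminating those to the left subtracts a form $S^-$ on its left corner. If $H_0$ is the diagonal block of $H$ and $H_1$ the block joining adjacent corners, then (G1) gives
$$W^{-1}=H_0-S^+-S^-,\qquad V^{-1}=C_0^{-1}\oplus C_0^{-1}+\begin{pmatrix}S^+&H_1\\H_1^{\mathsf T}&S^-\end{pmatrix}.$$
Together with a), this proves b).

At $(\bar v,\bar y,\bar z)$, the derivatives of $\mathcal E$ in the $v_k$ vanish because $\bar v=\bar z+\theta\bar y$. Its derivative in $z_k$ is twice the expression (\ref{lineeq}) for $(v,y)$, so it vanishes too. The added terms are critical where the noises are zero. Hence $\widetilde{\mathcal E}$ is critical in all variables except the $y_k$. This property survives the elimination of $z$, which proves c).
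\end{proof}

\begin{lemma}\label{lemlimitline}
In the limit, $W\to\delta^{-1}I$, $L\to1/\lambda$, $E\sim\epsilon/\lambda^2$ and $L'=O(\epsilon^2)$. Setting $b=(1+1/\lambda)/(\lambda\delta)$, we have
$$\Cov(y_0^+,v_1)\sim\epsilon b\lambda/\delta,\qquad \Cov(y_0^+,y_1^-)\sim\epsilon^2b^2\lambda/\delta,\qquad\Cov(y_0^+,y_1)=O(\epsilon^2).$$
In Proposition~\ref{propline}~c), the coefficients giving the coordinates of $\bar\xi_k$ other than $\bar v_k,\bar y_k$ tend to $0$.
\end{lemma}

\begin{proof}
We have $v_k-z_k=O(\epsilon^4)$ in $L^2$. Therefore $\Cov(v_k,v_0)\to\lambda^{|k|}/\delta$ and $\epsilon^{-1}\Cov(y_k,v_0)\to\frac{d}{d\lambda}(\lambda^{|k|}/\delta)$. In particular $\beta\sim\beta_0\epsilon$, where $\beta_0=(1+\lambda^{-2})/\delta$, and $\beta'=1+O(\epsilon^4)$. The first and last assertions follow, and (\ref{ports}) becomes
$$y_k^\pm=\beta v_k+(\kappa/\tau)(v_{k\pm1}-\lambda v_k)+u_k^\pm/\tau+O(\epsilon^3)\quad\text{in }L^2.$$
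Thus $y_0^+$ has covariance $O(\epsilon^2)$ with $y_0$ and $y_1$. Using $1-\lambda^2=\lambda\delta$ and $\Cov(u_0^+,u_1^-)=\kappa^2$, we also get
\begin{align*}
\epsilon^{-1}\Cov(y_0^+,v_1)&\to\beta_0\lambda/\delta+t\lambda=(\beta_0+t\delta)\lambda/\delta,\\
\epsilon^{-2}\Cov(y_0^+,y_1^-)&\to\beta_0^2\lambda/\delta+2\beta_0t\lambda-t^2\lambda^2+t^2=(\beta_0+t\delta)^2\lambda/\delta.
\end{align*}
By the choice of $t$, $\beta_0+t\delta=b$.

The matrix $V$ has an invertible limit, for which $(y_0,y_1)$ is independent of the other variables. So $L\to1/\lambda$ and $L',E\to0$. By (G2), the row $Ly_0-L'y_0^+-Ev_0-y_1$ is uncorrelated with $v_0$. This gives
$$\frac E\epsilon\to\delta\Big(\frac1\lambda\frac d{d\lambda}\frac1\delta-\frac d{d\lambda}\frac\lambda\delta\Big)=\frac1{\lambda^2}.$$
The row is also uncorrelated with $y_0^+$, which gives $L'=O(\epsilon^2)$.
\end{proof}

\subsection{The covariance on a polygon}
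We give the corner $j\in\Z/p\Z$ of a polygon three coordinates $(v_j,l_j,r_j)$. The coordinates $r_j$ and $l_{j+1}$ belong to the line containing the side $(j,j+1)$. Put $M=L+L'$ and consider the linear forms
$$\phi_j=v_j+\frac{L'}E(l_j+r_j),\qquad \alpha_j=Mr_j-E\phi_j-l_{j+1},\qquad \alpha_j'=Ml_j-E\phi_j-r_{j-1}.$$
They form a basis, because $M>1$ and
\begin{equation}\label{inversion}
\begin{split}
(M^2-1)r_j&=M(E\phi_j+\alpha_j)+E\phi_{j+1}+\alpha'_{j+1},\\
(M^2-1)l_j&=M(E\phi_j+\alpha'_j)+E\phi_{j-1}+\alpha_{j-1}.
\end{split}
\end{equation}
Given real numbers $m_j=m_{-j}$, $j\in\Z/p\Z$, we define a symmetric bilinear form $C$ on linear forms as follows. We set $C(\phi_i,\phi_j)=m_{i-j}$. We let $C(\alpha_j,\psi)$ be the coefficient of $r_j$ in $\psi$, and $C(\alpha_j',\psi)$ that of $l_j$. These rules are consistent: both ways of computing give $C(\alpha_j,\alpha'_j)=-L'$ and $C(\alpha_j,\alpha'_{j+1})=-1$, and all other pairs of distinct forms $\alpha,\alpha'$ give $0$. The form $C$ has dihedral symmetry.

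\begin{lemma}\label{lempolygon}
There are rational numbers $m_0,\dots,m_3$ such that, whatever the other $m_j$ are, the restriction of $C$ to the corners $0$ and $1$ is $V$, under the identification $(r_0,l_0,l_1,r_1)=(y_0,y_0^+,y_1,y_1^-)$. In the limit, $m_0\to1/\delta$ and $m_1,m_2,m_3\to\lambda/\delta$.
\end{lemma}

\begin{proof}
By (\ref{inversion}),
\begin{equation}\label{moments}
C(l_0,\phi_1)=\frac{E(Mm_1+m_2)}{M^2-1},\qquad C(l_0,r_1)=\frac{E^2(M^2m_1+2Mm_2+m_3)}{(M^2-1)^2}.
\end{equation}
So we can choose $m_0,\dots,m_3$ successively so that $C$ and $V$ agree on the pairs $(\phi_0,\phi_0)$, $(\phi_0,\phi_1)$, $(l_0,\phi_1)$ and $(l_0,r_1)$.

The forms $\alpha_0,\alpha_1',\phi_0,\phi_1,l_0,r_1$ are a basis for the two corners. Both $C$ and $V$ are invariant under the reflection exchanging these corners. They agree on every pair containing $\alpha_0$ or $\alpha_1'$, by (G2) and Proposition~\ref{propline}~b). Up to reflection, the only pairs left are $(l_0,\phi_0)$ and $(l_0,l_0)$. On corner $0$, both forms are invariant under exchanging $l_0$ and $r_0$, so we may replace these pairs by $(r_0,\phi_0)$ and $(r_0,r_0)$. Now $r_0$ is a combination of $\alpha_0,\alpha'_1,\phi_0,\phi_1$, and on their span the two forms agree.

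Since $L'/E\to0$, we have $m_0\to1/\delta$ and $m_1\to\lambda/\delta$. Moreover $E/(M^2-1)\sim\epsilon b/(M+1)$. Lemma~\ref{lemlimitline} and (\ref{moments}) then show that $(Mm_1+m_2)/(M+1)$ and $(M^2m_1+2Mm_2+m_3)/(M+1)^2$ both tend to $\lambda/\delta$.
\end{proof}

We fix these four numbers and write the others as
$$m_j=\gamma+\eta_j,\qquad \eta_j=\eta_{p-j},\qquad 4\leq j\leq p-4,$$
where $\gamma$ will always tend to $\lambda/\delta$. In the limit, $C$ is block diagonal. One block is the circulant matrix $(m_{i-j})$ on the variables $v_j$. The others are the pairs $(r_j,l_{j+1})$, with variances $1/\delta$ and correlation $\lambda$. For $\eta=0$, the circulant is a positive combination of the identity and the all-ones matrix, so the off-diagonal entries of its inverse are negative. By continuity, there is a neighborhood of $\eta=0$, locally uniform in $\lambda_*$, on which, for all late terms of the sequence,
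\begin{equation}\label{positive}
C\text{ is positive definite and }\nu_j:=-(C^{-1})_{v_0v_j}>0\text{ for }j\neq0.
\end{equation}
We only use such $\eta$. By (G2), the rows of $C^{-1}$ indexed by $r_j$ and $l_j$ are $\alpha_j$ and $\alpha_j'$.

Let $C(j)$ be the $3\times3$ block of $C$ between the corners $j$ and $0$. By (\ref{inversion}), the column $(v_j,l_j,r_j)$ equals $h_{-1}\phi_{j-1}+h_0\phi_j+h_1\phi_{j+1}$ plus a combination of $\alpha_{j-1},\alpha_j',\alpha_j,\alpha'_{j+1}$, for some fixed $h_i\in\mathbb Q^3$. Hence
\begin{equation}\label{blocks}
C(j)=\sum_{i,i'=-1}^1m_{j+i-i'}\,h_ih_{i'}^{\mathsf T}+C'(j),
\end{equation}
where $C'(j)$ does not depend on $m$ and vanishes for $3\leq j\leq p-3$. We write $h=h_{-1}+h_0+h_1$. In the limit, $h\to(1,0,0)$.

\section{The random walk and its fundamental solution}\label{secglobal}
\subsection{The operator}
A \emph{configuration} assigns to each vertex $w$ a number $v_w$, and a number $y_w^\ell$ for each line $\ell$ through $w$. Thus each vertex carries the coordinates of a wheel, and each corner carries three of them. On a sheet, we define
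\begin{equation}\label{Bethe}
B=\sum_{\text{polygons}}C^{-1}+\sum_{\text{vertices}}W^{-1}-\sum_{\text{corners}}C_0^{-1}.
\end{equation}

Let $\ell$ be a line of the sheet. Its vertices, and the polygons having a side in it, form a bi-infinite path in the incidence tree. For such a polygon, we call that side its \emph{entry side}. Every vertex or polygon off the path has an \emph{entry corner}, the one pointing towards the path. Denote by $H_\ell$ the copy of $H$ along $\ell$. Proposition~\ref{propline}~b) gives
\begin{equation}\label{decomposition}
B=H_\ell+\sum_{\substack{\text{polygons}\\\text{on the path}}}(C^{-1}-V^{-1})+\sum_{\substack{\text{other}\\\text{polygons}}}(C^{-1}-C_0^{-1})+\sum_{w\notin\ell}(W^{-1}-C_0^{-1}),
\end{equation}
where each subtracted matrix acts on the entry side or corner. By (G3) and Lemma~\ref{lempolygon}, all terms are positive semi-definite. There is a similar decomposition relative to a vertex, with $W^{-1}$ in place of $H_\ell$ and without the first sum.

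The row of $B$ indexed by $y_w^\ell$ only receives contributions from $w$, the two polygons along $\ell$ at $w$, and their corners at $w$. The corresponding rows of $C^{-1}$ and $V^{-1}$ coincide. So this row is that of $H_\ell$, namely (\ref{lineeq}). Since $B$ is symmetric, its row indexed by $v_w$ is
\begin{equation}\label{vrow}
Dv_w-\sum_{i\in\Z/p\Z}\sum_{j=1}^{p-1}\nu_jv_{wc_{i+1}\cdots c_{i+j}}-n\sum_{\ell\ni w}y_w^\ell
\end{equation}
for some constant $D$. Set $\omega=n/(1-\theta^2)$ and define an operator on functions on $\Gamma$ by
\begin{align*}
A\varphi(w)=(D+p\theta\omega)\varphi(w)&-\sum_{i\in\Z/p\Z}\sum_{j=1}^{p-1}\nu_j\varphi(wc_{i+1}\cdots c_{i+j})\\
&-\omega\sum_{i=1}^g\big(\varphi(wb_i)+\varphi(wb_i^{-1})\big).
\end{align*}
By (\ref{positive}) and the symmetry $\nu_j=\nu_{p-j}$, we can write
\begin{equation}\label{defmu}
A=D_0I-D_1P_\mu,
\end{equation}
where $D_1>0$ and $\mu$ is a symmetric, admissible, finitely supported probability measure with $\mu(e)=0$. If $\gamma$ and $\eta$ are rational, so are $D_0$, $D_1$ and $\mu$.

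We root the Bass--Serre tree at the sheet $F$. Every other sheet has an \emph{entry line}, which faces its parent sheet. Every pair of facing lines contains exactly one entry line.

\begin{proposition}\label{proppositive}
The operator $A$ is positive semi-definite on $\ell^2(\Gamma)$.
\end{proposition}

\begin{proof}
By (\ref{energy}) and (G1), the precision of the sequence $(v_k)$ is
$$H_v=n/\theta-n^2(\Lambda-U)^{-1}-(n/\theta)^2(\Lambda'-U)^{-1}.$$
Let $\Sigma=\theta\omega+n^2(\Lambda-U)^{-1}$. Since $\Lambda'-\Lambda=n(1-\theta^2)/\theta$, we have
$$\Sigma=\theta\omega\,\frac{\Lambda'-U}{\Lambda-U},\qquad \Sigma+H_v=\frac\omega\theta\,\frac{\Lambda-U}{\Lambda'-U}=\omega^2\Sigma^{-1}.$$

Let $\varphi$ be finitely supported and denote by $\varphi_\ell$ its restriction to a line $\ell$. Consider the configuration $\xi$ given by $v=\varphi$ and $y^\ell=n(\Lambda-U)^{-1}\varphi_\ell$. The rows (\ref{lineeq}) vanish on $\xi$, so (\ref{vrow}) gives
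$$\langle A\varphi,\varphi\rangle=\sum_{\text{sheets}}\langle B\xi,\xi\rangle+\sum_{(\ell,\ell')}\big(\langle\Sigma\varphi_\ell,\varphi_\ell\rangle+\langle\Sigma\varphi_{\ell'},\varphi_{\ell'}\rangle-2\omega\langle\varphi_\ell,\varphi_{\ell'}\rangle\big).$$
The second sum runs over facing lines, $\ell'$ being the entry line. The root sheet contributes a non-negative amount. By (\ref{decomposition}) and (G1), the sheet with entry line $\ell'$ contributes at least $\langle H_v\varphi_{\ell'},\varphi_{\ell'}\rangle$. Therefore
\[\langle A\varphi,\varphi\rangle\geq\sum_{(\ell,\ell')}\|\Sigma^{1/2}\varphi_\ell-\omega\Sigma^{-1/2}\varphi_{\ell'}\|^2\geq0.\qedhere\]
\end{proof}

\subsection{The fundamental solution}\label{secsolution}
We construct a configuration $\xi$ one sheet at a time. At $e$, we take the column of $W$ indexed by $v$. We then move away from $e$ in the incidence tree of $F$, giving each polygon or vertex the extension of the values on its entry corner. By (G3) and the decomposition of $B$ relative to $e$, the vector $B\xi$ equals $1$ at the coordinate $v_e$ and $0$ elsewhere. In particular, (\ref{lineeq}) vanishes on every line of $F$.

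Suppose now that $\xi$ is defined on a sheet and that (\ref{lineeq}) vanishes on a line $\ell$ of it, facing an entry line $\ell'$. We put on $\ell'$ the wheels $\bar\xi_k$ of Proposition~\ref{propline}~c). We fill in the sheet of $\ell'$ by successive extensions from entry sides and entry corners. By (\ref{decomposition}), $B\xi=H_{\ell'}\xi$ on this sheet. So $B\xi$ vanishes except at the coordinates $y^{\ell'}_w$. In particular, (\ref{lineeq}) vanishes on all the other lines of the sheet, and the construction continues. We set $f(w)=v_w$.

\begin{proposition}\label{propsolution}
We have $Af=\mathbf 1_e$.
\end{proposition}

\begin{proof}
From (\ref{mirror}) we get $ny=\omega(\bar v-\theta v)$ and $n\bar y=\omega(v-\theta\bar v)$. So for every line $\ell$ through $w$, entry line or not, $ny_w^\ell=\omega(f(w')-\theta f(w))$, where $w'$ faces $w$ across $\ell$. Substituting this in (\ref{vrow}) gives $Af(w)$. By construction, (\ref{vrow}) equals $1$ at $e$ and $0$ elsewhere.
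\end{proof}

\subsection{Transfer matrices}
A vertex $w\neq e$ is an \emph{entry vertex} if it lies on the entry line of its sheet. Otherwise it is \emph{ordinary}. We give each of them a parent and a state.
\begin{itemize}
\item The parent of an entry vertex is the vertex it faces across the entry line. Its state consists of the six values $(v,y)$ on the entry line at $w$ and at its two neighbors.
\item An ordinary vertex has an entry corner, say the corner $j$ of a polygon $Q$. We number $Q$ so that it is entered at the corner $0$ or along the side $(0,1)$. The parent of $w$ is the vertex $0$ of $Q$. Its state consists of seven values: the \emph{central} ones $(v_j,l_j,r_j)$, together with $(v_{j-1},r_{j-1})$ and $(v_{j+1},l_{j+1})$.
\end{itemize}
This defines a spanning tree of $\Gamma$ rooted at $e$.

The state of an entry vertex determines its wheel and the values on the $p$ polygons containing it, since $\bar z=\bar v-\theta\bar y$. The state of an ordinary vertex determines its wheel, the values on the $p-1$ polygons entered at it, and the values $(v,y)$ on the two adjacent sides of $Q$. In both cases, the state of each child is obtained from the state of $w$ by a \emph{transfer matrix} $T$. All our data have dihedral symmetry, so the list of these matrices depends only on whether $w$ is ordinary or an entry vertex. They are affine in $(\gamma,\eta)$, with rational coefficients which converge in the limit.

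Define a linear map $J$ on $(\R^7\otimes\R^7)\oplus(\R^6\otimes\R^6)$ by applying $T\otimes T$ and summing over the children. Then
\begin{equation}\label{squares}
\sum_{w\text{ in generation }k+1}f(w)^2=\langle\mathbf c,J^k\mathbf b\rangle,\qquad k\geq0.
\end{equation}
Here $\mathbf b$ is the sum of the tensor squares of the states of the children of $e$, and $\mathbf c$ extracts the coordinate $v_w\otimes v_w$.

The limits of the transfer matrices are given by Lemma~\ref{lemlimitline} and the limit of $C$.
\begin{enumerate}[(L1)]
\item The extension from a corner to a wheel is the extension by zero.
\item In a polygon entered at $0$, we have $v_j=\delta m_jv_0$, $l_1=\lambda r_0$ and $r_{-1}=\lambda l_0$. The other values $l_j,r_j$ with $j\neq0$ vanish.
\item Across a line, $(\bar v,\bar y)=(y,v)$. All the values $y$ on the other lines of the new sheet vanish, and its values $v$ depend only on $\bar v$.
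\end{enumerate}

\begin{lemma}\label{lemspectrum}
The limit of $J$ has the simple eigenvalue
$$\Theta=(p-1)\sum_{j=1}^{p-1}(\delta m_j)^2,$$
and its other eigenvalues have modulus at most $\lambda^2$. Moreover, $\langle\mathbf c,J^k\mathbf b\rangle$ tends to $\frac p{p-1}\delta^{-2}\Theta^{k+1}$.
\end{lemma}

\begin{proof}
Split the coordinates of the states into three groups: the values $y$ in ordinary states, the values $v$, and the values $y$ in entry states. By (L1)--(L3), the first group only feeds the first two, the second only feeds the last two, and the third feeds nothing. So the transfer matrices are simultaneously block triangular, and we may keep only their diagonal blocks when computing the spectrum of $J$. These blocks vanish when the child is an entry vertex. Between ordinary vertices, they depend only on the central values.

It remains to look at tensors of central values. The value $v$ is passed to the $(p-1)^2$ ordinary children with the factors $\delta m_j$, so $v\otimes v$ is multiplied by $\Theta$. Each of $l$ and $r$ is passed to a single child with the factor $\lambda$, and that child also receives $v$ with the factor $\lambda$. So any other basis tensor is sent to $0$ or to $\lambda^2$ times a basis tensor other than $v\otimes v$. Since $\Theta>\lambda^2$, the first claim follows.

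In the limit, $f(e)=1/\delta$, the values $y$ vanish on $F$, and $f$ vanishes outside $F$. As $p$ polygons are entered at $e$, the second claim follows from (L2).
\end{proof}

\section{Rationality of the spectral radius}\label{secradius}
In this section we prove Theorem~\ref{thmradius}, so $p\geq94$. We take $\gamma=m_1$. We let $\eta_j$ vanish except when $j$ or $p-j$ belongs to $\mathcal I=\{11,19,27,35,43\}$. These ten indices lie in $[11,p-11]$ and are at mutual distance at least $8$. Put
$$\sigma_1=\sum_{i\in\mathcal I}\eta_i,\qquad\sigma_2=\sum_{i\in\mathcal I}\eta_i^2.$$

\begin{lemma}\label{lemrankone}
We have $J=J_0+\sigma_1J_1+\sigma_2J_2$, where the $J_i$ are rational matrices independent of $\eta$, and $J_1$ has rank at most one.
\end{lemma}

\begin{proof}
By (\ref{blocks}), the transfer matrices to entry vertices only involve $m_j$ with $|j|\leq4$. The matrix $T_j$ to the ordinary child at the corner $j$ of a given polygon only involves $m_{j-4},\dots,m_{j+3}$. This window contains at most one of the ten indices. If it contains one, say $i$, then it lies in $[4,p-4]$ and the terms $C'$ play no role. In that case
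$$T_j=\sum_{d=-4}^3m_{j+d}N_d=\gamma N+\eta_iN_{i-j},\qquad N=\sum_dN_d,$$
where the matrices $N_d$ depend on the polygon but not on $j$.

The matrix $N$ is obtained by replacing all the relevant blocks of $C$ with $hh^{\mathsf T}$. So its image is contained in the line spanned by the ordinary state $\hat h$ read off three consecutive corners equal to $h$. Summing over the eight values of $j$ whose window contains $i$, we get
$$\sum_jT_j\otimes T_j=(8\gamma^2+2\gamma\eta_i)\,N\otimes N+\eta_i^2\sum_dN_d\otimes N_d.$$
We now sum over $i$ and over the polygons. The image of $J_1$ is contained in $\R\,\hat h\otimes\hat h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmradius}]
With our choice of $m$, the eigenvalue of Lemma~\ref{lemspectrum} is
$$\Theta=(p-1)\big((p-1)\lambda^2+4\lambda\delta\sigma_1+2\delta^2\sigma_2\big).$$
Fix a small rational $\sigma_2>0$, and choose $\lambda_*$ near $1/(p-1)$ so that $\Theta=1$ for $\sigma_1=0$. We take $\sigma_2$ so small that (\ref{positive}) holds on the sphere $\sum_{\mathcal I}\eta_i^2=\sigma_2$, and that $\Theta>3/4$ for $|\sigma_1|\leq\sqrt{\sigma_2}$. From now on $\eta$ ranges over this sphere, subject to $|\sigma_1|\leq\sqrt{\sigma_2}$.

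By Lemma~\ref{lemrankone}, $\det(I-J)$ is an affine function of $\sigma_1$ with rational coefficients. Its limit has a simple zero at $0$. So for a late term of the sequence of Lemma~\ref{lemrational}, it has a unique zero $\sigma_1^*$, which is rational and satisfies $|\sigma_1^*|<\sqrt{\sigma_2}$. By Lemma~\ref{lemspectrum} and the continuity of spectral projections, we can fix this term so that, in addition, the following holds for every $\eta$.
\begin{itemize}
\item The matrix $J$ has a simple real eigenvalue $\Theta(\sigma_1)>1/2$, and its other eigenvalues have modulus less than $1/2$.
\item We have $\Theta(-\sqrt{\sigma_2})<1$.
\item The spectral projection $\Pi$ for $\Theta(\sigma_1)$ satisfies $\langle\mathbf c,\Pi\mathbf b\rangle>0$.
\end{itemize}
Then $\Theta(\sigma_1^*)=1$, and $\Theta(\sigma_1)<1$ for $\sigma_1<\sigma_1^*$. By (\ref{squares}), $\|f\|_2$ is finite for $\sigma_1<\sigma_1^*$ and tends to infinity as $\sigma_1$ increases to $\sigma_1^*$.

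A positive definite rational quadratic form in four variables represents every positive rational number \cite[Chapter~IV]{Serre}. We apply this to the sum of squares on the vectors of $\mathbb Q^{\mathcal I}$ with zero sum, and to the number $\sigma_2-(\sigma_1^*)^2/5$. Adding $\sigma_1^*/5$ to each coordinate, we get a rational point $\eta^*$ of the sphere with sum $\sigma_1^*$. It is a limit of real points $\eta$ of the sphere with $\sigma_1<\sigma_1^*$.

The operator $A$ depends continuously on $\eta$ in norm. Suppose that it is invertible at $\eta^*$. Then $A^{-1}$ is uniformly bounded near $\eta^*$. By Proposition~\ref{propsolution}, $f=A^{-1}\mathbf 1_e$ whenever $f\in\ell^2(\Gamma)$, so $\|f\|_2$ stays bounded. This is a contradiction.

At $\eta^*$, the operator $A$ is thus positive semi-definite, by Proposition~\ref{proppositive}, and not invertible. By (\ref{defmu}), the top of the spectrum of $P_\mu$ is $D_0/D_1$. This number and the weights of $\mu$ are rational.
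\end{proof}

\begin{proof}[Proof of Corollary~\ref{corCayley}]
For $s$ in the support of $\mu$, choose integers $k_s\geq2$ proportional to $\mu(s)$, and let $N>2\max k_s$. The set of all $(s,\pm i)$ with $1\leq i\leq k_s$ is symmetric. It generates $\Gamma\times\Z/N\Z$, since $(s,2)(s,1)^{-1}=(e,1)$. The uniform measure on it projects to $\mu$. Taking the quotient by a finite normal subgroup does not change the spectral radius \cite{Kesten}.
\end{proof}

\section{Green function and Martin kernel}\label{secGreen}
We return to $p\geq14$. We now take $\eta=0$ and $\lambda_*=(p-1)^{-2}$.

\subsection{The Green function}
We first choose $\gamma$ so that $A$ annihilates the constants. The value of $A1$ is $p\sum_j(C^{-1})_{v_0v_j}$ plus a rational number independent of $\gamma$. As $C$ is block circulant, this sum is the entry $vv$ of $(\sum_jC(j))^{-1}$. By (\ref{blocks}), the matrix $\sum_jC(j)$ depends on $\gamma$ only through the rank one term $(p-7)\gamma hh^{\mathsf T}$. So $A1$ is a fractional linear function of $\gamma$ with rational coefficients. Its limit is
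$$\frac{p\delta}{1+6\lambda+(p-7)\delta\gamma}-(p-1)\delta,$$
which has a simple zero at $\gamma=\lambda/\delta$. Hence $A1=0$ has a rational solution $\gamma$ tending to $\lambda/\delta$. We use this value.

Then $A=D_1(I-P_\mu)$, which is invertible because $\Gamma$ is non-amenable. In Lemma~\ref{lemspectrum}, $\Theta=(p-1)^{-2}<1$, so $f\in\ell^2(\Gamma)$ by (\ref{squares}). Proposition~\ref{propsolution} gives
$$G(e,w)=D_1f(w).$$
This proves the first part of Theorem~\ref{thmGreen}. It also shows that $f>0$.

\subsection{Renewal vertices}
We say that an ordinary vertex is a \emph{renewal vertex} if its entry corner is the corner $7$ of a polygon entered at the corner $0$. By (\ref{blocks}), $C(6)=C(7)=C(8)=\gamma hh^{\mathsf T}$. So the state of a renewal vertex $w$ is $f(w)$ times a fixed vector. Consequently, on the descendants of $w$, the function $f/f(w)$ does not depend on anything that precedes $w$.

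\begin{proof}[Proof of Theorem~\ref{thmGreen}~(2)]
The function $G(x,\cdot)$ is given by the same construction, rooted at $x$. Call \emph{half-space} the union of the sheets on one side of an edge of the Bass--Serre tree. Our splitting comes from disjoint simple closed curves on the surface. So, when $\Gamma$ acts on the hyperbolic plane, a half-space is at finite Hausdorff distance from a half-plane.

Let $\mathcal O$ be an open arc of $\partial\Gamma$. Using powers of a hyperbolic element with attracting point in $\mathcal O$, we find a half-space $\mathcal H$ which contains neither $e$ nor $x$ and whose limit set lies in $\mathcal O$. On $\mathcal H$, the spanning trees rooted at $e$ and at $x$ coincide. Choose a renewal vertex $w\in\mathcal H$. Then $G(x,\cdot)/G(e,\cdot)$ is constant on the descendants of $w$.

Let $\ell$ be a line through $w$ other than the two lines of its entry corner. All the other vertices of $\ell$ descend from $w$, and so does the whole half-space behind $\ell$. Thus $K(x,\cdot)$ is constant on the interior of the limit set of this half-space, which is a sub-arc of $\mathcal O$.

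Finally, $K(x,\cdot)$ takes the values $\mathrm e^{\pm l(x)}$ at the two fixed points of $x$, where $l(x)$ is the stable translation length of $x$ for $d_G$, see \cite[Section~7.2]{DG}. Since $d_G$ is quasi-isometric to a word distance, $l(x)>0$. So $K(x,\cdot)$ is not constant.
\end{proof}

\subsection{The Poincar\'e series}
We end with the proof of Theorem~\ref{thmcount}. We use almost periodicity of a Dirichlet series, as in Ruelle's examples of flows which do not mix exponentially \cite{Ruelle}.

\begin{lemma}\label{lemgap}
There is $s_0\in(0,1)$ such that, for late terms of the sequence, the following holds. For any vertex $w$, the sum of $f(w')^{s_0}$ over the descendants $w'$ reached from $w$ without meeting a further renewal vertex is finite.
\end{lemma}

\begin{proof}
Since $(p-1)(p-2)\lambda_*<1$, we can choose $s_0\in(0,1)$ with $(p-1)(p-2)\lambda_*^{s_0}<1$. Consider a path of length $k$ going down the spanning tree from a vertex other than $e$, and the product of the limiting transfer matrices along it. By (L3), this product vanishes if the path crosses three lines. Otherwise, by (L1) and (L2), its norm is $O(\lambda_*^k)$.

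An ordinary vertex has $(p-1)(p-2)$ ordinary children which are not renewal vertices. So there are $O(k^2(p-1)^k(p-2)^k)$ paths of length $k$ which cross at most two lines and meet no further renewal vertex. Hence, for some $k$, the sum of $\|T_k\cdots T_1\|^{s_0}$ over all paths meeting no further renewal vertex is less than $1/2$, for both types of initial vertex. This inequality involves finitely many matrices, so it holds for late terms. The lemma follows by sub-multiplicativity.
\end{proof}

We fix such a term. This completes the choice of the measure in Theorem~\ref{thmGreen}.

\begin{proof}[Proof of Theorem~\ref{thmcount}]
Let $\mathcal P(s)=\sum_wf(w)^s$. Let $\mathcal P_0(s)$ be the part of this sum over the vertices reached from $e$ without meeting a renewal vertex, and $\mathcal P_1(s)$ the part over the first renewal vertices. Define $\mathcal Q_0$ and $\mathcal Q_1$ in the same way, starting from a renewal vertex $w$ and using $f/f(w)$, the vertex $w$ itself being counted in $\mathcal Q_0$. These series do not depend on $w$. By Lemma~\ref{lemgap}, all four converge absolutely for $\operatorname{Re}s\geq s_0$. Cutting paths at renewal vertices, we get
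\begin{equation}\label{renewal}
\mathcal P=\mathcal P_0+\mathcal P_1\mathcal Q_0\sum_{k\geq0}\mathcal Q_1^k=\mathcal P_0+\frac{\mathcal P_1\mathcal Q_0}{1-\mathcal Q_1}.
\end{equation}

Since $f\in\ell^2(\Gamma)$, we have $\mathcal Q_1(2)<1$. So every ratio occurring in $\mathcal Q_1$ is less than $1$, and $\mathcal Q_1$ is strictly decreasing on $[s_0,\infty)$. Since $\sum_wG(e,w)=\infty$, we have $\mathcal Q_1(1)\geq1$. Thus $\mathcal Q_1(s_*)=1$ for a unique $s_*\geq1$, which is the abscissa of convergence of $\mathcal P$. Formula (\ref{renewal}) extends $\mathcal P$ meromorphically to $\operatorname{Re}s>s_0$.

By Dirichlet's theorem on simultaneous approximation, there are real numbers $t_k\to\infty$ such that each of the four series, translated by $it_k$, converges to itself uniformly on $\operatorname{Re}s\geq s_0$. By Hurwitz's theorem, $1-\mathcal Q_1$ has zeros $s_k$ with $s_k-it_k\to s_*$. Moreover, $\mathcal P_1(s_k)\mathcal Q_0(s_k)$ tends to $\mathcal P_1(s_*)\mathcal Q_0(s_*)>0$. So $\mathcal P$ has non-real poles whose real parts tend to $s_*$.

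On the other hand, $\mathcal P(s)=f(e)^s\,s\int_0^\infty\mathcal N(T)\mathrm e^{-sT}dT$ for $\operatorname{Re}s>s_*$. An estimate as in the statement would have exponent $s_*$ in its main term. It would make $\mathcal P$ holomorphic on $\operatorname{Re}s>s'$, except at $s_*$, with $s'<s_*$. This is impossible.
\end{proof}

\end{document}
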